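\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\de}{\mathrm d}
\newcommand{\Hr}{\overline H}

\title[Reduced $L^p$-cohomology of solvable groups]
{On the reduced $L^p$-cohomology of unimodular solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether the reduced $L^p$-cohomology of amenable groups vanishes in all degrees for $1<p<\infty$, as it does for $p=2$.
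We answer this question in the negative for unimodular Lie groups.
For every $p>7$ there is a simply connected, unimodular, solvable Lie group with nonzero reduced $L^p$-cohomology in degree~$3$.
The cohomology class comes from a curved cone of characters of an abelian normal subgroup, on which all invariant continuous functions are constant.
In the opposite direction, we prove vanishing in all degrees and for all $1<p<\infty$ for infinite polycyclic groups, and more generally for infinite elementary amenable groups of type $\mathrm{FP}_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with Gromov's vanishing problem for the reduced $L^p$-cohomology of amenable groups.
We show that vanishing fails for unimodular solvable Lie groups, although it holds for all infinite polycyclic groups.

Cheeger and Gromov \cite{CG86} proved that the reduced $\ell^2$-cohomology of an infinite amenable group is zero in every degree.
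Gromov \cite[\S 8.A]{Gr93} asked whether this remains true for $1<p<\infty$.
For Lie groups with left-invariant metrics one has to assume unimodularity, since the $ax+b$ group is a hyperbolic plane.
Under that assumption the case $p=2$ is a theorem of Kyed, Petersen and Vaes \cite{KPV15}.

For $p\ne2$, most of what is known concerns degree~$1$.
In that degree Tessera \cite{Te09} proved vanishing for unimodular amenable connected Lie groups and for polycyclic groups; see \cite{Go15} for further discrete groups.
Vanishing in all degrees is known for groups with infinite centre, and under related commutation hypotheses, which cover the virtually nilpotent groups \cite{Gr93,Ka05,BRS14}.
Pansu \cite{Pa08} and Bourdon and R\'emy \cite{BR23} constructed nonzero classes of higher degree on non-unimodular solvable Lie groups.
To our knowledge, the problem in higher degrees was open both for unimodular solvable Lie groups and for polycyclic groups.

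We settle these two cases, and the answers are different.
For every $p>7$ we construct a simply connected, unimodular, solvable Lie group with nonzero reduced $L^p$-cohomology in degree~$3$.
Thus a contractible homogeneous Riemannian manifold can have F{\o}lner sets and nonzero reduced $L^p$-cohomology at the same time.
On the other hand, we prove vanishing for every finitely generated amenable group that has a nontrivial torsion-free abelian normal subgroup of finite rank.
We do not decide the question for arbitrary finitely generated amenable groups.

Both results are guided by Casimir functions.
By Wigner's lemma, a central element of the enveloping algebra without constant term acts as zero on cohomology.
One should therefore look for cohomology where the Casimir functions are constant.
Belti\c t\u a and Belti\c t\u a \cite[Cor.~3.7, Cor.~4.2]{BB23} showed that an open dense coadjoint quasi-orbit, or a dense finite union of open orbits, forces this constancy.
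Their examples are semidirect products with a vector group, or extensions of a nilpotent group by a flow that dilates its centre.
A similar constancy holds for our groups, but not on generic representations, which are seen by $L^2$.
Instead it holds on a cone of positive codimension.
The curvature of that cone makes superpositions of its characters $p$-integrable for large~$p$, and this produces the class.
For polycyclic groups, the norm form of a number field gives a Casimir function which is a product of linear forms.
Its zero set is flat, and this leads to vanishing.
No theorem of \cite{BB23} is needed in the proofs.

The paper is organized as follows.
Section~\ref{Sect2} contains the definitions and two lemmas.
In Section~\ref{Sect3} we construct the Lie groups (Theorem~\ref{main}), the smallest of which have dimension~$10$ (Example~\ref{ten}).
In Section~\ref{Sect4} we prove the vanishing results for discrete groups (Theorem~\ref{vanish} and Corollary~\ref{poly}).

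\subsection*{General notation}
Throughout, $1<p<\infty$ and $1/p+1/q=1$.
Forms and cochains have complex coefficients.
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $p$, on the group and on the auxiliary functions that have been fixed.
The Lebesgue measure of a set $E$ is $|E|$.
The space of real polynomials of degree at most $d$ in one variable is $P_d$, with the Euclidean structure in which the monomials are orthonormal.

\section{Preliminaries}\label{Sect2}

\subsection*{Reduced cohomology}
Let $G$ be a connected Lie group with a left-invariant Riemannian metric.
Its reduced $L^p$-cohomology $L^p\Hr{}^k(G)$ is the space of closed $k$-forms in $L^p$, modulo the closure of $\{\de\beta\mid \beta\in L^p,\ \de\beta\in L^p\}$.
Differentials are taken in the sense of currents.
This space does not depend on the choice of the left-invariant metric.
The following criterion is standard; compare \cite{Pa08}.

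\begin{lemma}\label{dual}
Let $\omega\in L^p$ and $\eta\in L^q$ be smooth closed forms on $G$, of degrees $k$ and $\dim G-k$.
If $\int_G\omega\wedge\eta\ne0$, then $L^p\Hr{}^k(G)\ne0$ and $L^q\Hr{}^{\dim G-k}(G)\ne0$.
\end{lemma}

\begin{proof}
Since the metric is complete, there are smooth compactly supported functions $0\le\zeta_j\le1$ with $\zeta_j\to1$ pointwise and $\|\de\zeta_j\|_\infty\to0$.
If $\beta,\de\beta\in L^p$, then
\[
\int\de\beta\wedge\eta=\lim_j\int\zeta_j\,\de\beta\wedge\eta=-\lim_j\int\de\zeta_j\wedge\beta\wedge\eta=0 .
\]
So $\eta$ defines a continuous functional on $L^p\Hr{}^k(G)$ which is nonzero on the class of~$\omega$.
The other assertion is symmetric.
\end{proof}

\begin{remark}\label{cochains}
For a countable group $\Gamma$, the reduced cohomology $\Hr{}^k(\Gamma,\ell^p\Gamma)$ is computed from the equivariant maps $\Gamma^{k+1}\to\ell^p\Gamma$, with the topology of pointwise convergence.
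Evaluation at the unit element identifies these maps with the functions on $\Gamma^{k+1}$ that are $p$-summable on every orbit of the diagonal left action.
The differential becomes the simplicial coboundary.
The continuous functionals on this space are the $q$-summable chains supported on finitely many orbits.
By the Hahn--Banach theorem, $\Hr{}^k(\Gamma,\ell^p\Gamma)=0$ if and only if every cocycle pairs to zero with every such chain that is a cycle.
\end{remark}

\subsection*{Sublevel sets of polynomials}
Given integers $d_1,\dots,d_r\ge1$, put
\begin{equation}\label{data}
V_1:=P_{d_1}\oplus\dots\oplus P_{d_r},\qquad
m:=\sum_i d_i,\qquad
\kappa:=\sum_i\frac{d_i(d_i+1)}2 .
\end{equation}
We regard $f=(f_1,\dots,f_r)\in V_1$ as a map $\RR\to\RR^r$.
The substitution $f\mapsto f(b+\lambda\,\cdot)$ has determinant $\lambda^\kappa$ on $V_1$.
Define
\[
M(f):=\bigl|\{t\in[0,1]\mid f(t)\in[-1,1]^r\}\bigr| .
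\]
The next lemma is an elementary relative of the theorem of Arkhipov, Chubarikov and Karatsuba on the singular integral in Tarry's problem \cite{ACK04}.

\begin{lemma}\label{sublevel}
If $p>\kappa+1$, then $M\in L^p(V_1)$.
\end{lemma}

\begin{proof}
The set defining $M(f)$ has at most $2m$ boundary points in $(0,1)$, so it has at most $2m+1$ components.
Let $0<\delta<1$ and $N:=\lceil(4m+2)/\delta\rceil$.
If $M(f)>\delta$, that set contains one of the $N$ intervals $[j/N,(j+1)/N]$.
By an affine substitution, the maps $f\in V_1$ that send a given interval of length $1/N$ into $[-1,1]^r$ form a set of measure $CN^\kappa$.
Hence $|\{M>\delta\}|\lesssim\delta^{-\kappa-1}$.
Since $M\le1$, the assertion follows.
\end{proof}

\section{Unimodular solvable Lie groups with nonzero reduced cohomology}\label{Sect3}

In this section we prove the main result (Theorem~\ref{main}).
We first define a family of groups.
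We then construct two closed forms on them and compute their pairing.

Fix the data \eqref{data}, and let $V:=V_1\oplus P_2$ and $n:=\dim V$.
The elements of $V$ are written $x=(f,g)$.
Let $0<w<1$ and $u>0$ be real numbers such that
\begin{equation}\label{unimod}
nw+2u+1=\kappa .
\end{equation}
Let $H$ be $\RR^3$ with the product
\[
(b,c,s)(b',c',s')=(b+e^{-s}b',\ c+e^{us}c',\ s+s').
\]
An element $h=(b,c,s)$ acts linearly on $V$ by
\begin{equation}\label{action}
(hf)(\tau)=e^{-ws}f\bigl(e^{s}(\tau-b)\bigr),\qquad
(hg)(\tau)=e^{-ws}g\bigl(e^{-us}(\tau-c)\bigr).
\end{equation}
We consider the simply connected solvable Lie group
\[
G:=V\rtimes H,\qquad (x,h)(x',h')=(x+hx',hh').
\]
By \eqref{unimod},
\begin{equation}\label{det}
\det(h|_V)=e^{(\kappa-3u-nw)s}=e^{(1-u)s}.
\end{equation}
The forms $\de s$, $e^s\de b$, $e^{-us}\de c$ and the $n$ components of the $V$-valued form $h^{-1}\de x$ are left-invariant.
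We declare them orthonormal.
By \eqref{det}, the Riemannian volume is the Lebesgue measure in the coordinates $(x,b,c,s)$.
In these coordinates the Jacobian matrix of a right translation is triangular with diagonal entries~$1$.
Therefore $G$ is unimodular.

Fix a smooth nondecreasing function $\Theta$ on $\RR$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
For $\tau\in[0,1]$ consider the functions and closed $1$-forms on $G$ given by
\[
t:=e^s(b-\tau),\qquad t':=e^{-us}c,\qquad
\theta_\tau:=\de(\Theta(t)),\qquad \theta':=\de(\Theta(t')).
\]
We also need the linear maps
\[
\Lambda_\tau\colon V\to\RR^r\times P_2,\qquad \Lambda_\tau(f,g):=(f(\tau),g).
\]
By \eqref{action} we have $\Lambda_\tau h(f,g)=e^{-ws}\bigl(f(-t),\,g(e^{-us}\cdot{}-t')\bigr)$. Hence
\begin{equation}\label{gain}
\|\Lambda_\tau h\|\lesssim e^{-ws}\qquad\text{if } s\ge0\text{ and }t,t'\in[0,1].
\end{equation}
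Fix a smooth function $\Psi\ge0$ with compact support in $(-1,1)^r\times P_2$ and with $\Psi(0)>0$.
Define smooth forms of degrees $2$ and $3$ on $G$ by
\[
\alpha:=\int_0^1\Psi(\Lambda_\tau x)\,\theta_\tau\wedge\theta'\,\de\tau,
\qquad
\omega:=\de\bigl(\Theta(s)\alpha\bigr).
\]

\begin{lemma}\label{omega}
Assume that $p>\kappa+1$.
Then $\alpha$ is $p$-integrable on $\{0\le s\le S\}$ for every $S>0$.
If moreover $\kappa+u-p<pw$, then $\omega\in L^p$.
\end{lemma}

\begin{proof}
We have
\[
\theta_\tau=\Theta'(t)(e^s\de b+t\,\de s),\qquad
\theta'=\Theta'(t')(e^{-us}\de c-ut'\,\de s).
\]
So $\theta_\tau\wedge\theta'$ is uniformly bounded, and it vanishes unless $t,t'\in[0,1]$.
Let $s\ge0$.
Since $\de(\Lambda_\tau x)=(\Lambda_\tau h)(h^{-1}\de x)$, it follows from \eqref{gain} that $|\de(\Psi(\Lambda_\tau x))|\lesssim e^{-ws}$ where $t,t'\in[0,1]$.
Substituting $\tau=b-e^{-s}t$ in the integrals that give $\alpha$ and $\de\alpha$, we obtain
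\[
|\alpha|\lesssim\mu,\qquad|\de\alpha|\lesssim e^{-ws}\mu,
\]
where, for a fixed ball $B\subset P_2$,
\[
\mu:=e^{-s}M\bigl(f(b-e^{-s}\,\cdot)\bigr)\,\mathbf 1_B(g)\,\mathbf 1_{[0,2]}(b)\,\mathbf 1_{[0,e^{us}]}(c).
\]
The determinant of $f\mapsto f(b-e^{-s}\,\cdot)$ has absolute value $e^{-\kappa s}$.
Lemma~\ref{sublevel} therefore gives
\[
\int\mu^p\,\de x\,\de b\,\de c\lesssim e^{(\kappa+u-p)s}.
\]
This proves the first assertion.
The form $\omega=\Theta'(s)\,\de s\wedge\alpha+\Theta(s)\,\de\alpha$ vanishes for $s\le0$, and $|\omega|\lesssim e^{-ws}\mu$ for $s\ge0$.
Hence $\|\omega\|_p^p\lesssim\int_0^\infty e^{(\kappa+u-p-pw)s}\,\de s<\infty$.
\end{proof}

We turn to the dual form. The function
\[
a(x):=\int_0^1\Psi(\Lambda_\tau x)\,\de\tau
\]
is continuous and nonzero, and $0\le a(f,g)\lesssim M(f)\mathbf 1_B(g)$.
From now on we assume $p>\kappa+1$, so that $a\in L^p(V)$.
Let $e_1,e_2\in V$ be the constant polynomials $1$ in the first summand $P_{d_1}$ and in the last summand $P_2$, respectively. Put
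\[
\Omega:=\{v\in V^*\mid v(e_1)\ne0,\ v(e_2)\ne0\}.
\]
The functions
\begin{equation}\label{F}
F(x)=\int_{V^*}\widehat F(v)e^{iv(x)}\,\de v,\qquad \widehat F\in C_c^\infty(\Omega),
\end{equation}
are dense in $L^q(V)$.
Indeed, those with $\widehat F\in C_c^\infty(V^*)$ are dense.
If $\rho\in C_c^\infty(\RR)$ equals $1$ near $0$, then the Fourier multiplier $\rho(Rv(e_j))$ is an average at scale $R$ along $\RR e_j$.
It tends strongly to $0$ on $L^q(V)$ as $R\to\infty$, because $1<q<\infty$.
So we may multiply $\widehat F$ by $\prod_j(1-\rho(Rv(e_j)))$, which proves the density.
Consequently we can fix a function $F$ as in \eqref{F} with
\begin{equation}\label{nonzero}
\int_V a(x)F(x)\,\de x\ne0 .
\end{equation}

Fix also a Schwartz function $\varphi$ on $V$ with integral $1$, such that $\int\varphi(y)e^{iv(y)}\de y=0$ for $|v|\ge1$.
For $y\in V$ define $\Phi_y\colon G\to V$ by $\Phi_y(x,h):=x+hy$.
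With $\mathrm{vol}$ denoting the volume form of $V$, put
\[
\eta:=\int_V\varphi(y)\,\Phi_y^*(F\,\mathrm{vol})\,\de y .
\]
On compact subsets of $G$, all derivatives of $\Phi_y^*(F\,\mathrm{vol})$ grow at most polynomially in~$y$.
Since $F\,\mathrm{vol}$ is closed, $\eta$ is a smooth closed form of degree $n=\dim G-3$.

\begin{lemma}\label{eta}
If $\kappa+u-p>\bigl(m+\frac{p-1}2\bigr)w$, then $\eta\in L^q$.
\end{lemma}

\begin{proof}
Step 1:
Let $(\varepsilon_I)$ be the orthonormal basis of left-invariant $n$-forms given by our coframe, and let $\varepsilon$ be the product of the components of $h^{-1}\de x$.
By \eqref{det}, $\Phi_0^*(F\,\mathrm{vol})=e^{(1-u)s}F(x)\varepsilon$.
The map $\Phi_y$ is the composition of $\Phi_0$ with the right translation by $y\in V\subset G$.
The pullback of $\varepsilon$ by this translation is left-invariant.
It equals $\sum_IQ_I(y)\varepsilon_I$ for some polynomials $Q_I$, since $\mathrm{Ad}(y)=1+\mathrm{ad}\,y$.
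Therefore
\[
\eta=e^{(1-u)s}\sum_IF_{I,h}(x)\,\varepsilon_I,\qquad
F_{I,h}(x):=\int_V\varphi(y)Q_I(y)F(x+hy)\,\de y .
\]
Clearly $\|F_{I,h}\|_{L^1(V)}\lesssim1$.
The Fourier transform of $F_{I,h}$ is uniformly bounded, and is supported in
\[
E_h:=\{v\in\operatorname{supp}\widehat F\mid |v\circ h|\le1\}.
\]
Hence $\|F_{I,h}\|_{L^\infty(V)}\lesssim|E_h|$, and so
\begin{equation}\label{fibre}
\int_V|\eta(x,h)|^q\,\de x\lesssim e^{q(1-u)s}|E_h|^{q-1}.
\end{equation}

Step 2:
Let $v\in E_h$.
Evaluating $v\circ h$ on monomials gives
\begin{align}
|v((\tau-b)^j)|&\le e^{(w-j)s}&&\text{in each summand }P_{d_i},\text{ for }0\le j\le d_i,\label{box1}\\
|v((\tau-c)^2)|&\le e^{(w+2u)s}&&\text{in the last summand }P_2.\label{box2}
\end{align}
On $\operatorname{supp}\widehat F$ the functional $v$ is bounded, and $v(e_1)$, $v(e_2)$ are bounded away from zero.
The case $j=0$ of \eqref{box1} thus gives $s\ge-s_0$ for a constant $s_0$.
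The case $j=1$ then gives $|b|\lesssim1$, since $w<1$.
The leading term of $v((\tau-c)^2)$ as a polynomial in $c$ is $v(e_2)c^2$, so \eqref{box2} gives $|c|\lesssim e^{(u+w/2)s}$.

The numbers $v((\tau-b)^j)$ in \eqref{box1} are coordinates on $V_1^*$, and they differ from the standard coordinates by a unipotent matrix.
Those with $j=0$ are bounded on $E_h$, and so is the restriction of $v$ to the last summand.
Using \eqref{box1} for $j\ge1$, we get
\[
|E_h|\lesssim\prod_{i=1}^r\prod_{j=1}^{d_i}e^{(w-j)s}=e^{(mw-\kappa)s}.
\]

Step 3:
We integrate \eqref{fibre} over the region of $H$ found in Step~2. This gives
\[
\|\eta\|_q^q\lesssim\int_{-s_0}^\infty e^{\gamma s}\,\de s,\qquad
\gamma:=q(1-u)+(q-1)(mw-\kappa)+u+\frac w2 .
\]
Since $(p-1)q=p$ and $(p-1)(q-1)=1$, we have
\[
(p-1)\gamma=p-u-\kappa+\Bigl(m+\frac{p-1}2\Bigr)w .
\]
This is negative by hypothesis.
\end{proof}

\begin{lemma}\label{pairing}
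Assume that
\begin{equation}\label{window}
p>\kappa+1\qquad\text{and}\qquad \Bigl(m+\frac{p-1}2\Bigr)w<\kappa+u-p<pw .
\end{equation}
Then $\int_G\omega\wedge\eta=\pm\int_V a(x)F(x)\,\de x\ne0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{omega} and \ref{eta}, the form $\omega\wedge\eta$ is integrable.
It is the differential of $\beta:=\Theta(s)\alpha\wedge\eta$.
Fix $S\ge1$.

On the hypersurface $\{s=S\}$ we have $\theta_\tau\wedge\theta'=\Theta'(t)\Theta'(t')\,\de t\wedge\de t'$, which is a multiple of $\de b\wedge\de c$.
So only the term $F(x+hy)\,\mathrm{vol}$ of $\Phi_y^*(F\,\mathrm{vol})$ contributes to $\beta$ there.
After the substitution $x\mapsto x-hy$ we find, for a suitable orientation,
\begin{equation}\label{slice}
\int_{\{s=S\}}\beta
=\int\Psi(\Lambda_\tau x-\Lambda_\tau hy)\,F(x)\varphi(y)\,\Theta'(t)\Theta'(t')\,\de x\,\de y\,\de t\,\de t'\,\de\tau .
\end{equation}
Here $t,t',\tau\in[0,1]$ and $h=(\tau+e^{-S}t,\,e^{uS}t',\,S)$.
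The integrals converge absolutely, since $\Psi$ is bounded.

On $\{s\le S\}$, the form $\beta$ is supported over a compact subset of $H$.
It is integrable there, by the first assertion of Lemma~\ref{omega} and H\"older's inequality.
Choose $\zeta\in C_c^\infty(V)$ equal to $1$ near $0$.
Over that compact subset, the differential of $\zeta(x/R)$ tends uniformly to $0$ as $R\to\infty$.
Stokes' formula for $\zeta(x/R)\beta$ therefore gives, in the limit,
\[
\int_{\{s\le S\}}\omega\wedge\eta=\pm\int_{\{s=S\}}\beta .
\]

Finally let $S\to\infty$.
By \eqref{gain}, $|\Lambda_\tau hy|\lesssim e^{-wS}|y|$ in \eqref{slice}.
The functions $\varphi$ and $\Theta'$ have integral~$1$.
By dominated convergence \eqref{slice} tends to $\int_VaF$, which is nonzero by \eqref{nonzero}.
\end{proof}

\begin{theorem}\label{main}
For every $p>7$ there is a connected, simply connected, unimodular, solvable Lie group $G$ such that
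\[
L^p\Hr{}^3(G)\ne0\qquad\text{and}\qquad L^q\Hr{}^{\dim G-3}(G)\ne0 .
\]
\end{theorem}

\begin{proof}
By Lemmas \ref{dual} and \ref{pairing}, it suffices to find data satisfying \eqref{unimod} and \eqref{window}.
Put $\kappa:=\lceil p\rceil-2$. Then $\kappa\ge6$ and
\[
\kappa+1<p\le\kappa+2<\frac{3\kappa-1}2 .
\]
There are degrees $d_1,\dots,d_r$ that give this value of $\kappa$ in \eqref{data} and satisfy $2m\le\kappa+2$.
For $\kappa=6,7,\dots,11$ take respectively
\[
(3),\quad(3,1),\quad(3,1,1),\quad(3,2),\quad(4),\quad(4,1).
\]
For larger $\kappa$ append entries equal to $3$; each of them increases both $\kappa$ and $2m$ by~$6$.

Since $2m<p+1$, we can choose $\sigma$ with $m+\frac{p-1}2<\sigma<p$. Define
\[
w:=\frac{3\kappa-1-2p}{n+2\sigma},\qquad u:=p-\kappa+\sigma w .
\]
We have $0<3\kappa-1-2p<p-1<2\sigma$, so $0<w<1$ and $u>0$.
The definition of $w$ gives \eqref{unimod}.
Since $\kappa+u-p=\sigma w$, the inequalities \eqref{window} hold as well.
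\end{proof}

\begin{example}\label{ten}
Take $V=P_3\oplus P_2$, $w=1/7$ and $u=2$.
Then $m=3$, $\kappa=6$, $n=7$, and \eqref{unimod} holds.
The group $G$ has dimension $10$.
Its Lie algebra has a basis $D,T,U,X_0,\dots,X_3,Y_0,Y_1,Y_2$ in which the nonzero brackets not involving $D$ are
\[
[T,X_j]=X_{j-1},\qquad [U,Y_j]=Y_{j-1}\qquad(j\ge1).
\]
The operator $\mathrm{ad}\,D$ is diagonal, with the following eigenvalues, whose sum is zero:
\[
\begin{array}{ccccc|cccc}
T&X_0&X_1&X_2&X_3&U&Y_0&Y_1&Y_2\\ \hline
7&1&-6&-13&-20&-14&1&15&29
\end{array}
\]
Condition \eqref{window} reads $7<p<107/15$. For these exponents, $L^p\Hr{}^3(G)\ne0$.
\end{example}

\begin{remark}
Here is the relation with the orbit picture of the Introduction.
As functions of $x\in V$, the coefficients of $\omega$ are superpositions of the characters $e^{iv}$, where $v$ lies in the cone
\[
\mathcal C:=\{\xi\circ\Lambda_\tau\mid \tau\in\RR,\ \xi\in(\RR^r\times P_2)^*\}.
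\]
In Example~\ref{ten} we have $\mathcal C=\mathcal C_1\times P_2^*$, where $\mathcal C_1$ is the cone over a twisted cubic.
Apart from the origin, $\mathcal C_1$ consists of two relatively open $H$-orbits.
By \eqref{gain}, every $H$-orbit in $\mathcal C$ accumulates at $0$.
So all continuous $H$-invariant functions on $V^*$ are constant on~$\mathcal C$.
\end{remark}

\section{Reduced cohomology of groups with abelian normal subgroups of finite rank}\label{Sect4}

In the groups of Section~\ref{Sect3}, one element contracts the whole centre of the nilradical.
For polycyclic groups, the product formula rules out this behaviour.
We now show that it also forces the reduced cohomology to vanish.
The argument extends the familiar one for groups with infinite centre \cite{Gr93}, which uses translations at bounded distance from the identity.
We use several translations, each of which has that property on a half-space only.

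\begin{proposition}\label{halfspaces}
Let $\Gamma$ be a countable cocompact lattice in a locally compact group $L$.
Let $\lambda_1,\dots,\lambda_\nu\colon L\to\RR$ be continuous homomorphisms with sum zero, where $\nu\ge1$.
Let $W_1,\dots,W_\nu$ be closed noncompact subgroups of $\bigcap_j\ker\lambda_j$.
Assume that for every $i$ and every $t\in W_i$ the set
\[
\{x^{-1}tx\mid x\in L,\ \lambda_i(x)\ge0\}
\]
is relatively compact.
Then $\Hr{}^k(\Gamma,\ell^p\Gamma)=0$ for all $k\ge0$ and $1<p<\infty$.
\end{proposition}

\begin{proof}
The group $\Gamma$ is infinite, so the case $k=0$ is clear.
Let $k\ge1$.
Let $z$ be a cocycle and $\xi$ a cycle as in Remark~\ref{cochains}.
We must show that $\langle z,\xi\rangle=0$.

Step 1:
Call a set of simplices $[x_0,\dots,x_l]\in L^{l+1}$ \emph{controlled} if there are a finite set $T\subset L$ and a compact set $C\subset L$ such that always $x_i\in T\Gamma$ and $x_i^{-1}x_j\in C$.
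Any set $xC$ contains at most $\#T\cdot\#(C^{-1}C\cap\Gamma)$ points of $T\Gamma$.
So each point is a vertex of boundedly many simplices of a controlled set.
Call a chain \emph{admissible} if its coefficients are $q$-summable and its support is controlled.
The cycle $\xi$ is admissible.
The boundary operator $\partial$ and the left translations by elements of $L$ preserve admissibility.

Choose a retraction $\pi\colon L\to\Gamma$ such that $\{\pi(x)^{-1}x\mid x\in L\}$ is relatively compact.
Extend $z$ to a cocycle on $L^{k+1}$ by composing with $\pi$ in each variable.
The map $\pi$ sends a controlled set into finitely many $\Gamma$-orbits, with fibres of bounded size.
These orbits and this bound depend only on $C$ and $\#T$.
So $z$ is $p$-summable on a controlled set, uniformly over its left translates.
It follows that
\begin{equation}\label{two}
\langle z,\partial\beta\rangle=0,\qquad\lim_{t\to\infty}\langle z,t\beta'\rangle=0
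\end{equation}
for all admissible chains $\beta$ of degree $k+1$ and $\beta'$ of degree $k$.
The first relation follows by rearranging an absolutely convergent sum.
For the second, the uniform bound reduces it to the case of a single simplex.
The image under $\pi$ of its translates then leaves every finite subset of a finite union of orbits.

Step 2:
Fix $t_i\in W_i$ for $i=1,\dots,\nu$, and let $\xi_0:=\xi$.
We construct admissible cycles $\xi_1,\dots,\xi_\nu$ with the following properties:
\begin{enumerate}
\item[(a)] $\xi_i-(t_i-1)\xi_{i-1}$ is the boundary of an admissible chain;
\item[(b)] $\lambda_1,\dots,\lambda_i$ are negative at every vertex of every simplex of $\xi_i$.
\end{enumerate}
Write $\xi_{i-1}=\xi'+\xi''$, where $\xi'$ consists of the simplices having at least one vertex with $\lambda_i\ge0$.
The prism operator
\[
\Pi[x_0,\dots,x_l]:=\sum_{j=0}^l(-1)^j[x_0,\dots,x_j,t_ix_j,\dots,t_ix_l]
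\]
satisfies $\partial\Pi+\Pi\partial=t_i-1$.
Every vertex $x$ of $\xi'$ has the form $x'c$, with $\lambda_i(x')\ge0$ and $c$ in a fixed compact set.
By hypothesis, $x^{-1}t_ix$ then stays in a compact set.
So $\Pi\xi'$ is admissible. Put
\[
\xi_i:=(t_i-1)\xi_{i-1}-\partial\Pi\xi'=(t_i-1)\xi''+\Pi\partial\xi' .
\]
This is an admissible cycle satisfying (a).
Since $\partial\xi'=-\partial\xi''$, every vertex of $\xi_i$ equals $x$ or $t_ix$ for some vertex $x$ of $\xi''$.
All the $\lambda_j$ vanish on $t_i$, so (b) follows.

Step 3:
The $\lambda_j$ have sum zero, so (b) gives $\xi_\nu=0$.
By (a) and \eqref{two},
\[
\langle z,(t_\nu-1)\cdots(t_1-1)\xi\rangle=0\qquad\text{for all }t_i\in W_i .
\]
Let $t_\nu\to\infty$ in $W_\nu$, then $t_{\nu-1}\to\infty$ in $W_{\nu-1}$, and so on.
By \eqref{two}, each limit removes one factor.
We are left with $\langle z,\xi\rangle=0$.
\end{proof}

\begin{theorem}\label{vanish}
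Let $\Gamma$ be a finitely generated group with a nontrivial torsion-free abelian normal subgroup $A$ of finite rank.
Assume that the image of $\Gamma$ in $\mathrm{GL}(A\otimes\QQ)$ is virtually solvable; by the Tits alternative, this holds whenever $\Gamma$ is amenable.
Then $\Hr{}^k(\Gamma,\ell^p\Gamma)=0$ for all $k\ge0$ and $1<p<\infty$.
\end{theorem}

\begin{proof}
Step 1:
Restriction to a subgroup $\Gamma_0$ of finite index is injective on reduced cohomology, by transfer.
Moreover, $\ell^p\Gamma$ is a finite sum of copies of $\ell^p\Gamma_0$.
We may therefore assume that the image of $\Gamma$ has connected solvable Zariski closure.
Then $[\Gamma,\Gamma]$ acts unipotently on $A\otimes\QQ$.

Let $\KK$ be a minimal nonzero invariant subspace of $A\otimes\QQ$, and replace $A$ by $A\cap\KK$.
The fixed vectors of $[\Gamma,\Gamma]$ in $\KK$ form a nonzero invariant subspace, so $\Gamma$ acts on $\KK$ through an abelian group.
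By Schur's lemma we may identify $\KK$ with a number field, on which $\Gamma$ acts through a homomorphism $\chi\colon\Gamma\to\KK^\times$.

Step 2:
Write the ad\`ele ring of $\KK$ as $\KK_\infty\times\mathbb A_f$.
Let $\overline A$ be the closure of $A$ in $\mathbb A_f$, and put $W:=\KK_\infty\times\overline A$.
The group $A$ contains a finitely generated subgroup $A_0$ of full rank.
The closure $\overline{A_0}$ is open in $\mathbb A_f$ and meets $\KK$ in $A_0$.
Hence $\overline A=A+\overline{A_0}$, the subgroup $W$ is open, and $\KK\cap W=A$.
Since $\KK$ is a cocompact lattice in its ad\`eles, $A$ is a cocompact lattice in $W$.

The group $\Gamma$ acts on $W$ through $\chi$, and $\chi$ is trivial on $A$.
So we can form
\[
L:=(W\rtimes\Gamma)/\{(-a,a)\mid a\in A\}.
\]
This group contains $W$ as an open normal subgroup and $\Gamma$ as a cocompact lattice.
The homomorphism $\chi$ extends to $L$, trivially on $W$.

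Step 3:
Let $\Sigma$ consist of the archimedean places of $\KK$ and the finite places $v$ for which $|\chi|_v$ is not identically~$1$.
This set is finite, since $\Gamma$ is finitely generated.
For $v\in\Sigma$, the completion $\KK_v$ is contained in $W$.
Indeed, if $v$ is finite, then $W\cap\KK_v$ is an open subgroup of $\KK_v$ invariant under an expanding scalar.

Put $\lambda_v:=\log|\chi|_v$, with the normalized absolute values.
The product formula gives $\sum_{v\in\Sigma}\lambda_v=0$.
For $t\in\KK_v$ and $x\in L$ we have $x^{-1}tx=\chi(x)^{-1}t$, which is bounded in $\KK_v$ on $\{\lambda_v\ge0\}$.
Proposition~\ref{halfspaces} now applies to the subgroups $\KK_v$, $v\in\Sigma$.
\end{proof}

\begin{corollary}\label{poly}
Let $\Gamma$ be an infinite elementary amenable group of type $\mathrm{FP}_\infty$, for instance an infinite virtually polycyclic group.
Then $\Hr{}^k(\Gamma,\ell^p\Gamma)=0$ for all $k\ge0$ and $1<p<\infty$.
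\end{corollary}

\begin{proof}
By a theorem of Kropholler, an elementary amenable group of type $\mathrm{FP}_\infty$ has a normal subgroup of finite index that is torsion-free and solvable of finite rank; see \cite{Kr93,KMN09}.
For virtually polycyclic groups this is classical.
Apply Theorem~\ref{vanish} to the last nontrivial term of the derived series of that subgroup.
\end{proof}

\begin{example}
Let $\Gamma=\ZZ^d\rtimes\ZZ$ be defined by a matrix in $\mathrm{SL}_d(\ZZ)$ with irreducible characteristic polynomial and positive eigenvalues.
It is a lattice in a Lie group $\RR^d\rtimes\RR$.
The subgroups $\KK_v$ are the eigenlines $\RR Z_1,\dots,\RR Z_d$.
The product formula says that $Z_1\cdots Z_d$ is a Casimir function of this Lie group.
The operator $(t_d-1)\cdots(t_1-1)$ in the proof of Proposition~\ref{halfspaces} is the corresponding finite difference operator.
\end{example}

\end{document}
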